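\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}/p\mathbb{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Littlewood problem modulo a prime]{A sharp bound in the Littlewood problem modulo a prime}
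\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonempty set $A \subseteq \Zp$ with $|A| \leq p/2$ satisfies
\[ \sum_r |\wh{1_A}(r)| \gg \log |A|. \]
This is best possible, and settles the Littlewood problem modulo a prime.

We also strengthen the approximate intermediate value theorem of Green and Konyagin. If $f : \Zp \to \R$ has $\E f = 0$ and $\|\wh f\|_1 \leq 1$, then $\min |f| \ll (\log p)^{-5/9}$; the previous record exponent, due to Sanders, was $1/2 - \epsilon$. If in addition $\max|f| \ll \min |f|$, then $\min |f| \ll (\log\log p)^2/\log p$, which is optimal apart from the numerator.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Littlewood conjectured that the exponential sum over any $N$ integers has $L^1$-norm $\gg \log N$. This was proved by Konyagin \cite{Ko} and by McGehee, Pigno and Smith \cite{MPS}, and Alsalem \cite{Al} has recently found the exact minimum for large $N$. These arguments exploit the ordering of $\Z$. Our subject is the same problem in $\Zp$, $p$ prime, where no ordering is available.

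Let $\E$ denote the average over $\Zp$, and put $\chi_r(x) := e^{-2\pi i rx/p}$. For a function $f$ on $\Zp$ we write $\wh f(r) := \E f \overline{\chi_r}$ and $\|\wh f\|_1 := \sum_r |\wh f(r)|$, so that $f = \sum_r \wh f(r)\chi_r$.

\begin{question}
Is $\|\wh{1_A}\|_1 \gg \log |A|$ for all $A \subseteq \Zp$ with $1 \leq |A| \leq p/2$?
\end{question}

Arithmetic progressions show that one cannot ask for more. For $|A| = \lfloor p/2 \rfloor$, Green and Konyagin \cite{GK} obtained the lower bound $(\log p/\log\log p)^{1/3}$. Sanders \cite{Sa1} raised this to $(\log p)^{1/2}(\log\log p)^{-3/2}$, and gave the expected bound for dense sets the name of the Green--Konyagin--Littlewood conjecture. Konyagin and Shkredov \cite{KS} answered the question for $|A| \leq \exp((\log p/\log\log p)^{1/3})$. For arbitrary sizes, the bound $(\log |A|)^{1/4 - o(1)}$ follows from \cite{Sa2}. Further results are surveyed in \cite{Ga}. We show that the answer is always yes.

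\begin{theorem}\label{thmA}
Suppose that $f : \Zp \to \Z$ is nonzero at exactly $N$ points, where $1 \leq N \leq p/2$. Then $\|\wh f\|_1 \geq 10^{-3}\log N$. In particular, the minimum of $\|\wh{1_A}\|_1$ over sets of size $\lfloor p/2\rfloor$ has order $\log p$.
\end{theorem}

Green and Konyagin derived their bound from an approximate intermediate value theorem, the main result of \cite{GK}. It says that a real function with $\E f = 0$ and $\|\wh f\|_1 \leq 1$ has $\min|f| \ll (\log\log p/\log p)^{1/3}$. They report that the work of Sanders improves this to $(\log p)^{-1/2+\epsilon}$. We pass the exponent $1/2$. In the next three statements $p$ is a large prime.

\begin{theorem}\label{thmB}
If $f : \Zp \to \R$ has $\E f = 0$ and $\|\wh f\|_1 \leq 1$, then
\[ \min_x |f(x)| \ll (\log p)^{-5/9}. \]
\end{theorem}

A rescaled step function shows that no bound better than $O(1/\log p)$ is possible \cite{GK}. In that example $\max|f|$ and $\min|f|$ are comparable, and for all such functions we come close to the truth.

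\begin{theorem}\label{thmC}
If $f : \Zp \to \R$ has $\E f = 0$ and $\|\wh f\|_1 \leq 1$, then
\[ \min_x |f(x)| \ll \Big(\frac{\|f\|_\infty}{\log p}\Big)^{1/2}\log\log p. \]
In particular, if $\max |f| \leq K \min |f|$ then $\min|f| \ll K(\log\log p)^2/\log p$.
\end{theorem}

As in \cite{GK}, there is an application to a question of Gowers. The function $x \mapsto |A \cap (B+x)|/p - |A||B|/p^2$ satisfies the hypotheses of Theorem \ref{thmB}, by Cauchy--Schwarz and Parseval, and we obtain the following.

\begin{theorem}
For any $A, B \subseteq \Zp$ there is an $x$ with
\[ \big| |A \cap (B+x)| - |A||B|/p \big| \ll p(\log p)^{-5/9}. \]
\end{theorem}

We have not been able to decide whether Theorem \ref{thmB} holds with the bound $O(1/\log p)$. The proof of Theorem \ref{thmA}, given in \S\ref{sec2}, depends on integrality. Theorems \ref{thmB} and \ref{thmC} require a separate analytic method, which occupies \S\S\ref{sec3}--\ref{sec5}. Implied constants are absolute, and $\EE$ and $\PP$ refer to auxiliary random choices.

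\section{The determinant argument, and the sharp lower bound}\label{sec2}

Let $f : \Zp \to \Z$, and consider the $p \times p$ matrix $T = (f(x+y))_{x,y}$. Its singular values are the numbers $p|\wh f(r)|$. Write $T_{XY}$ for the submatrix with rows $X$ and columns $Y$, and $\rk$ for rank over $\F$. Call a subset of $\Zp$ \emph{$q$-random} if it contains each point independently with probability $q$, and define
\[ \rho(q) := \EE \rk T_{XY}, \]
where $X$ and $Y$ are independent and $q$-random. The plan is to show that each dyadic range of $q$ on which $\rho(q) \gg qp$ contributes $\gg 1$ to $\|\wh f\|_1$, and that there are $\gg \log N$ such ranges.

\begin{lemma}\label{lemdet}
We have $\displaystyle \|\wh f\|_1 \geq \frac{\log 2}{\pi p}\int_0^1 \rho(q)\,\frac{dq}{q^2}$.
\end{lemma}

\begin{proof}
Let $B$ be an integer matrix with nonzero singular values $s_1,\dots,s_j$. The product of the $s_i^2$ is the sum of the squares of the $j \times j$ minors of $B$, so it is at least $1$. Hence
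\[ \det(I + BB^{\top}) = \prod_i (1+s_i^2) \geq \prod_i 2s_i \geq 2^j \geq 2^{\rk B}. \]
By the Cauchy--Binet formula, the left side is the sum of the squares of all the minors of $B$, the empty minor being $1$. A given $j \times j$ minor of $T$ appears in $T_{XY}$ with probability $q^{2j}$. Therefore
\[ \EE \det(I + T_{XY}T_{XY}^{\top}) = \det(I + q^2TT^{\top}), \]
and Jensen's inequality gives
\[ \rho(q)\log 2 \leq \sum_r \log\big(1 + q^2p^2|\wh f(r)|^2\big). \]
Now use the identity $\int_0^\infty \log(1+a^2q^2)q^{-2}\,dq = \pi a$, valid for $a \geq 0$.
\end{proof}

\noindent\textit{Remark.} The last step is Coulson's integral formula \cite{Co}. The same integral is a principal tool in \cite{Al}, where it is bounded below using outer functions and the ordering of $\Z$.

\medskip
Our substitute for the ordering is the next proposition. Its proof is by majority vote, a device borrowed from linearity testing \cite{BLR}.

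\begin{proposition}\label{proprank}
Suppose that $0 < q \leq 1$ and $\rho(q) \leq qp/200$. Then there is a polynomial $h$ over $\F$, either zero or of degree less than $qp/50$, such that $f(z) \not\equiv h(z) \pmod p$ for fewer than $1/q$ values of $z$.
\end{proposition}

\begin{proof}
All linear algebra is over $\F$. Let $\omega = (X,Y)$ be a pair of sets. Say that $\omega$ \emph{spans the row} $x$ if $T_{xY} = aT_{XY}$ for some row vector $a$, and that it \emph{spans the column} $y$ if $T_{Xy} = T_{XY}b$ for some column vector $b$. When both hold, define the \emph{prediction}
\begin{equation}\label{pred}
g_\omega(x,y) := aT_{Xy} = aT_{XY}b = T_{xY}b.
\end{equation}
The first expression does not involve $b$ and the last does not involve $a$, so the value is independent of both choices.

From now on $\omega = (X,Y)$ and $\omega' = (X',Y')$ consist of four independent $(q/2)$-random sets.

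\medskip
\noindent\textit{Claim 1.} For each $x$, the pair $(X, Y \cup Y')$ spans the row $x$ with probability at least $0.99$.

Let $\mathcal{A}_x$ be the event that $(X\setminus\{x\}, Y \cup Y')$ does not span the row $x$. It is independent of the event $x \in X$. Its probability is the same for all $x$, since $T$ is unchanged on shifting rows by $t$ and columns by $-t$. The rows $x \in X$ for which $\mathcal{A}_x$ holds are linearly independent in $T_{X, Y \cup Y'}$. Thus
\[ \tfrac12 qp\, \PP(\mathcal{A}_x) \leq \EE \rk T_{X,Y \cup Y'} \leq \rho(q), \]
and $\PP(\mathcal{A}_x) \leq 0.01$. This proves the claim. The same argument applies to columns.

\medskip
\noindent\textit{Claim 2.} There is a function $h : \F \to \F$ such that, for every $x$ and $y$, with probability at least $0.96$ the prediction $g_\omega(x,y)$ is defined and equals $h(x+y)$.

Call a row \emph{good} if it is spanned by both $(X,Y \cup Y')$ and $(X', Y \cup Y')$. Call a column \emph{good} if it is spanned by both $(X \cup X',Y)$ and $(X \cup X',Y')$. Any given row or column is good with probability at least $0.98$.

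If $x$ and $y$ are good then both $g_\omega(x,y)$ and $g_{\omega'}(x,y)$ are defined. Writing $T_{x,Y \cup Y'} = aT_{X,Y \cup Y'}$ and $T_{X \cup X',y} = T_{X \cup X',Y'}b'$, we find that
\begin{equation}\label{agree}
g_\omega(x,y) = aT_{Xy} = aT_{XY'}b' = T_{xY'}b' = g_{\omega'}(x,y).
\end{equation}
So $\sum_{c \in \F} \PP(g_\omega(x,y) = c)^2 \geq 0.96$, and a unique value $c$ has probability at least $0.96$. By the shift invariance used above, it depends only on $x+y$.

\medskip
\noindent\textit{Claim 3.} If $h \neq 0$, and $h$ is written as a polynomial of degree $D < p$, then $D + 1 \leq qp/50$.

Given $\omega$, let $I$ and $J$ be the sets of rows and of columns that are good with probability at least $3/4$ over $\omega'$. By Markov's inequality, $2p - |I| - |J|$ has expectation at most $0.16p$, so it exceeds $p/2$ with probability at most $0.32$. We may therefore fix $\omega$ with
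\[ |I| + |J| \geq 3p/2 \quad\text{and}\quad \rk T_{XY} \leq 2\rho(q). \]
If $(x,y) \in I \times J$ then \eqref{agree} holds with probability at least $1/2$ over $\omega'$, whilst $g_{\omega'}(x,y) = h(x+y)$ with probability at least $0.96$. Hence $g_\omega(x,y) = h(x+y)$. In \eqref{pred} we may choose $a$ in terms of $x$ alone and $b$ in terms of $y$ alone. It follows that the matrix $(h(x+y))_{I \times J}$ has rank at most $2\rho(q)$.

This matrix also equals $V_I C V_J^{\top}$, where $V_I = (x^i)_{x \in I,\, 0 \leq i \leq D}$ and $C_{ij}$ is the coefficient of $x^iy^j$ in $h(x+y)$. The matrix $C$ is invertible, since $C_{ij} = 0$ for $i + j > D$ and $p \nmid \binom{D}{i}$. The Vandermonde matrix $V_I$ has rank $\min(|I|,D+1) \geq (D+1)|I|/p$, and likewise for $V_J$. By Sylvester's rank inequality,
\[ 2\rho(q) \geq \rk V_I + \rk V_J - (D+1) \geq (D+1)/2, \]
as required.

\medskip
\noindent\textit{Claim 4.} The set $E := \{z : f(z) \neq h(z) \text{ in } \F\}$ has fewer than $1/q$ elements.

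Let $\omega$ be random once more, and put $E_\omega := \{y \in E : g_\omega(0,y) = h(y)\}$. Then $\EE|E_\omega| \geq 0.96|E|$. If $(X,Y \cup Y')$ spans the row $0$, with coefficient vector $a$, then $g_\omega(0,y) = aT_{Xy} = f(y)$ for all $y \in Y'$ at which the prediction is defined. In that case $Y'$ misses $E_\omega$. So Claim 1 and the concavity of $n \mapsto 1 - (1-q/2)^n$ on $[0,|E|]$ give
\[ 0.01 \geq \EE\big(1 - (1-q/2)^{|E_\omega|}\big) \geq 0.96\big(1 - (1-q/2)^{|E|}\big). \]
If $|E| \geq 1/q$ then the right side exceeds $0.3$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $\|\wh f\|_1 \geq \|f\|_\infty \geq 1$, we may assume that $\log N > 1000$ and that no nonzero value of $f$ is divisible by $p$.

Let $2/N \leq q \leq 1$, and suppose that $\rho(q) \leq qp/200$. The polynomial $h$ of Proposition \ref{proprank} differs from $f$ at fewer than $N/2 \leq p/4$ points. It thus has at least $p/4$ zeros, and so vanishes identically. But then it differs from $f$ at $N$ points, a contradiction.

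Hence $\rho(q) > qp/200$ throughout this range, and Lemma \ref{lemdet} yields
\[ \|\wh f\|_1 \geq \frac{\log 2}{200\pi}\log (N/2) \geq 10^{-3}\log N. \qedhere \]
\end{proof}

\section{Properties of frames}\label{sec3}

We turn to real-valued functions. As in \cite{GK,Sa1}, we look for a structured set of frequencies to which little further $\ell^1$-mass of $\wh f$ can be added cheaply. In those papers a Bohr set is narrowed in all directions at each step. We use Gaussian cutoffs, and pay only for the directions in which they are narrowed.

In this section $f : \Zp \to \R$ has $\E f = 0$ and $\|\wh f\|_1 \leq M$, where $M \geq 1$. We write
\[ \sigma(S) := \sum_{r \in S}|\wh f(r)|, \qquad f_S := \sum_{r \in S}\wh f(r)\chi_r. \]
Let $P$ exceed a large absolute constant, put $L := \log P$, and suppose that $\beta \geq 1$ satisfies
\begin{equation}\label{standing}
7\beta ML \leq P \quad\text{and}\quad \log p \geq 14\beta ML.
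\end{equation}
For a finite sequence $\Theta$ in $\Zp$, let $\langle \Theta\rangle$ be the set of its $\{0,\pm1\}$-combinations.

\begin{definition}[Frame]
A \emph{frame} consists of a Euclidean space $V$ of dimension $d \geq 0$, a lattice $\Lambda \subseteq V$ whose vectors of length at most $1$ span $V$, and a homomorphism $\phi : \Lambda \to \Zp$. The \emph{height} of $r \in \Zp$ is $\|r\| := \inf\{|n| : \phi(n) = r\} \in [0,\infty]$, and $B(H) := \{r : \|r\| \leq H\}$.
\end{definition}

By Hadamard's inequality, $\det\Lambda \leq 1$, and $|n| \geq \det \Lambda$ for all nonzero $n \in \Lambda$.

\begin{proposition}\label{propframe}
There is a frame with $d \leq 7\beta ML$ and the following properties.
\begin{enumerate}
\item[(i)] Nonzero vectors of $\ker\phi$ have length greater than $P^6$. In particular, each $r \in B(P^5)$ has a unique shortest preimage $\wt r$.
\item[(ii)] For every unit vector $v \in V$,
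\[ \sum_{2/P \leq \|r\| \leq P^5} |\wh f(r)|\frac{(\wt r\cdot v)^2}{|\wt r|^2} \leq \frac{4}{\beta}. \]
\item[(iii)] If $H \geq 1$, $4H \leq H' \leq P^5$ and $|\Theta| \leq P^2$, then
\[ \sigma\big((\langle\Theta\rangle + B(H))\setminus B(H')\big) \leq \frac{9L|\Theta|}{\beta\log(H'/2H)}. \]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi(t)$ be $\log(P^5/t)$, truncated so as to lie in $[0,6L]$. Give each frame the score
\[ \beta\sum_r |\wh f(r)|\psi(\|r\|) + \log\det\Lambda - d\log(2P^6), \]
and choose one whose score is within $1/2$ of the supremum. The frame with $d = 0$ has score $0$. Hence ours has $d \leq 7\beta ML$ and $\det\Lambda \geq e^{-7\beta ML}$. We compare it with three other frames, in none of which any height is larger.

(i) Suppose that $\phi(n) = 0$ and $0 < |n| \leq P^6$. Write $n = jn_0$ with $n_0$ primitive and $j \geq 1$. Then $j \leq P^6e^{7\beta ML} < p$, and so $\phi(n_0) = 0$ because $p$ is prime. Projecting onto $n_0^\perp$ gives a frame of dimension $d-1$ and determinant $\det\Lambda/|n_0|$. The score rises by at least $\log 2 > 1/2$, which is impossible.

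(ii) Apply the map $n \mapsto n - \frac12(n\cdot v)v$. This halves the determinant and reduces $|n|^2$ by $\frac34(n\cdot v)^2$. For each $r$ in the sum, $\psi(\|r\|)$ rises by at least $\frac38(\wt r\cdot v)^2/|\wt r|^2$. The sum is therefore at most $\frac{8}{3\beta}(\log 2 + \frac12)$.

(iii) We may assume that $m := |\Theta| \geq 1$. Pass to $\Lambda \oplus P^{-1}\Z^m$, sending the new basis vectors to the terms of $\Theta$. The last two terms of the score fall by at most $8Lm$ in total. Each $r$ in the set under consideration now has height at most $H + 1 \leq 2H$, so $\psi(\|r\|)$ rises by at least $\log(H'/2H)$. The bound follows.
\end{proof}

Fix such a frame. Call a real function $g$ \emph{low} if $|\wh g| \leq |\wh f|1_{B(P^5)}$. Its \emph{lifts} are the real periodic functions
\[ G_s(y) := \sum_r \wh g(r)e^{-s|\wt r|^2}e^{i\wt r\cdot y} \qquad (y \in V,\ s \geq 0). \]
Let $F_s$ denote the lifts of $f_{B(P^5)}$. Each $F_s$ is continuous with mean zero, and therefore \emph{vanishes somewhere}. We write $f^{(u)}$ for the low function whose lifts are $F_{u+s}$.

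\begin{lemma}\label{lemder}
If $g$ is low and $0 \leq s \leq 2$ then, everywhere on $V$,
\[ \|\nabla^2G_s\|_{\mathrm{op}} \ll \frac{1}{\beta(s+P^{-10})}, \qquad |\nabla G_s|^2 \ll \frac{M}{\beta(s+P^{-10})}. \]
\end{lemma}

\begin{proof}
For a unit vector $v$, consider $\sum_r|\wh g(r)|(\wt r\cdot v)^2e^{-s|\wt r|^2}$. Heights below $2/P$ contribute at most $4M/P^2 \leq 1/\beta$. For the others, use Proposition \ref{propframe}(ii) and $|\wt r|^2e^{-s|\wt r|^2} \leq \min(1/s,P^{10})$. This proves the first bound, and the second follows from the same estimate by Cauchy--Schwarz.
\end{proof}

Let $(Z_t)$ be $\sqrt2$ times a standard Brownian motion in $V$, so that $\EE e^{in\cdot Z_t} = e^{-t|n|^2}$. Since $\partial_sG_s = \Delta G_s$, It\^o's formula gives
\begin{equation}\label{ito}
G_{s-t}(y+Z_t) = G_s(y) + \int_0^t \nabla G_{s-\tau}(y+Z_\tau)\cdot dZ_\tau \qquad (0 \leq t \leq s).
\end{equation}
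We return to $\Zp$ by means of the cutoffs
\[ w_{y,s} := \sum_{n \in \Lambda}e^{-s|n|^2}e^{in\cdot y}\overline{\chi_{\phi(n)}} \qquad (y \in V,\ s \geq P^{-8}). \]
They are non-negative by Poisson summation, and $w_{y,s+t} = \EE w_{y+Z_t,s}$.

\begin{lemma}\label{lemcut}
We have
\begin{enumerate}
\item[(i)] $|\E w_{y,s}\chi_r| \leq e^{-s\|r\|^2} + e^{-P^2}$ for all $r$;
\item[(ii)] $\E w_{y,s} = 1 + O(e^{-P^2})$ and $\E w_{y,s}f = F_s(y) + O(Me^{-P^2})$;
\item[(iii)] $\E w_{y,1}g^j = \EE G_0(y+Z_1)^j + O(M^je^{-P^2})$ for low $g$ and $0 \leq j \leq P/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orthogonality gives $\E w_{y,s}\chi_r = \sum_{\phi(n) = r}e^{-s|n|^2}e^{in\cdot y}$. The points of this fibre are $P^6$-separated, so at most one has $|n| < P^6/2$. By volume packing, at most $(l+2)^d$ have $|n| < (l+1)P^6/2$. The points with $|n| \geq P^6/2$ thus contribute at most
\[ \sum_{l \geq 1}(l+2)^Pe^{-l^2P^4/4} \leq e^{-P^2}. \]
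All three parts follow on expanding in characters. For (iii), note that a sum of $j$ vectors $\wt r$ has length less than $P^6/2$.
\end{proof}

Large heights are handled with dissociated sets, as in Chang's theorem \cite{Ch}. If $\Omega = -\Omega$ contains $0$, call $\Theta$ \emph{$\Omega$-dissociated} if no nontrivial $\{0,\pm1\}$-combination of its terms lies in $\Omega$. A \emph{Riesz product} on $\Theta$ is a function
\[ R = \prod_{\theta\in\Theta}\big(1 + t_\theta\re(\zeta_\theta\chi_\theta)\big), \]
where $t_\theta,\zeta_\theta$ are complex, $|t_\theta| \leq 1$ and $|\zeta_\theta| = 1$. We call it \emph{real} if the $t_\theta$ are real, in which case $R \geq 0$. Part (ii) of the next lemma is a form of Sanders's analogue of Chang's theorem \cite{Sa1}, which rests on an idea of M\'ela \cite{Me}.

\begin{lemma}\label{lemriesz}
Let $w = w_{y,1}$ and $10 \leq H \leq P$. Let $\Theta$ be $B(H)$-dissociated, with $|\Theta| \leq H^2$.
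\begin{enumerate}
\item[(i)] We have $|\E wR\chi_r| \leq 2$ for every Riesz product $R$ on $\Theta$ and every $r$.
\item[(ii)] If $g$ is real and $\E wR|g| \leq 3$ for every real Riesz product $R$ on $\Theta$, then
\[ \sum_{\theta\in\Theta}|\E wg\chi_\theta| \ll \log(2 + \|\wh g\|_1). \]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $R^+$ be the product with all $t_\theta = \zeta_\theta = 1$. Termwise comparison, positivity and Lemma \ref{lemcut}(i) give, in turn,
\[ |\E wR\chi_r| \leq \E w_{0,1}R^+\chi_r \leq \E w_{0,1}R^+ \leq 1 + 2^{|\Theta|}(e^{-H^2} + e^{-P^2}) \leq 2. \]

(ii) Take all $t_\theta$ equal to $t$, and consider the polynomial $\Pi(t) := \E wRg$. For suitable $\zeta_\theta$, the sum to be estimated is $\Pi'(0)$. We have $|\Pi| \leq 3$ on $[-1,1]$. By (i), $|\Pi| \leq 2\|\wh g\|_1$ on the unit disc, and the coefficients of $\Pi$ obey the same bound. So the truncation of $\Pi$ at degree $D := \lceil\log_2(2+2\|\wh g\|_1)\rceil$ is bounded by $4$ on $[-\frac12,\frac12]$. Bernstein's inequality gives $\Pi'(0) \leq 8D$.
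\end{proof}

\begin{lemma}\label{lemcover}
Let $S \subseteq \Zp$, let $b : S \to [0,\infty)$, and let $m$ be a positive integer. Suppose that every $\Omega$-dissociated $\Theta \subseteq S$ with $|\Theta| \leq m$ satisfies
\[ \sigma\big(S\cap(\langle\Theta\rangle+\Omega)\big) \leq \kappa|\Theta| \quad\text{and}\quad \sum_{\theta\in\Theta}b(\theta) \leq Q. \]
Then $\sum_{r \in S}|\wh f(r)|b(r) \leq (\kappa + \sigma(S)/m)Q$.
\end{lemma}

\begin{proof}
Examine the elements of $S$ in decreasing order of $b$, adding each to $\Theta$ if this preserves dissociativity. Stop if $|\Theta|$ reaches $m$. Any unexamined element has $b \leq Q/m$, so these contribute at most $\sigma(S)Q/m$. The examined elements with $b \geq \tau$ lie in $\langle\Theta_\tau\rangle + \Omega$, where $\Theta_\tau := \{\theta \in \Theta : b(\theta) \geq \tau\}$. So the examined elements contribute at most $\int_0^\infty\kappa|\Theta_\tau|\,d\tau \leq \kappa Q$.
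\end{proof}

\section{The proof of Theorem \ref{thmC}}\label{sec4}

It is convenient to rescale. Suppose that $\E f = 0$, that $0 < \epsilon \leq |f| \leq 1$, and that $\|\wh f\|_1 \leq M$ with $M \geq 1$. We claim that
\begin{equation}\label{bounded}
\log p \ll \epsilon^{-2}M\log^2(2M/\epsilon).
\end{equation}
Take $P := (C_0M/\epsilon)^4$ and $\beta := C_0\epsilon^{-2}L$, where $C_0$ is a large constant. The first condition in \eqref{standing} holds. If the second fails then \eqref{bounded} follows, so assume that it holds too. Put $u := P^{-8}$, choose a zero $y$ of $F_{1+u}$, and let $w := w_{y,1}$. We shall show that $\E wf^2$ is impossibly small.

First consider the small heights. Lemma \ref{lemcut}(ii) gives $|F_s| \leq 2$ for $s \geq u$. Apply Landau's inequality $\|\varphi'\|_\infty^2 \leq 4\|\varphi\|_\infty\|\varphi''\|_\infty$ on lines in $V$. With Lemma \ref{lemder}, it gives $|\nabla F_s|^2 \ll 1/\beta s$ for $u \leq s \leq 2$. By Lemma \ref{lemcut}(iii) and \eqref{ito},
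\[ \E w(f^{(u)})^2 \ll \int_u^{1+u}\frac{ds}{\beta s} + M^2e^{-P^2} \ll \frac{L}{\beta}. \]

For the large heights, apply Lemma \ref{lemcover} with $S$ the complement of $B(P^3)$, $\Omega = B(P)$, $m = \lfloor P\rfloor$ and $b(r) = |\E wf\chi_r|$. Proposition \ref{propframe}(iii) allows $\kappa = 9/\beta$. Since $|f| \leq 1$, Lemma \ref{lemriesz} allows $Q \ll L$. On $B(P^3)$ we have $1 - e^{-u\|r\|^2} \leq P^{-2}$. Consequently
\[ |\E wf(f - f^{(u)})| \ll MP^{-2} + (1/\beta + M/P)L \ll L/\beta. \]

Finally $f^2 \leq (f^{(u)})^2 + 2f(f - f^{(u)})$, so that
\[ \epsilon^2/2 \leq \E wf^2 \ll L/\beta = \epsilon^2/C_0. \]
This is false for large $C_0$, and \eqref{bounded} is proved.

Now let $f$ be as in Theorem \ref{thmC}, and suppose that $\delta := \min|f|$ exceeds $(\|f\|_\infty/\log p)^{1/2}$. Since $\|f\|_\infty \geq \delta$, we have $\delta > 1/\log p$. Applying \eqref{bounded} to $f/\|f\|_\infty$, with $M = 1/\|f\|_\infty$ and $\epsilon = \delta/\|f\|_\infty$, gives $\log p \ll \|f\|_\infty\delta^{-2}(\log\log p)^2$. This is the theorem. \qed

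\section{The proof of Theorem \ref{thmB}}\label{sec5}

When $f$ is much larger than its minimum, Lemma \ref{lemriesz}(ii) loses too much if applied to $f$. We apply it instead to an approximation of $\sgn f$. The key observation is that, since $f$ avoids a neighbourhood of zero, a small part of its Fourier series can be deleted with almost no effect on its sign.

After rescaling, it suffices to derive a contradiction from
\[ \E f = 0, \qquad |f| \geq 1, \qquad \|\wh f\|_1 \leq M, \qquad \log p \geq 14M^{9/5}, \]
for $M$ larger than an absolute constant. Set
\[ P := M^4, \quad \beta := M^{4/5}/L, \quad \kappa := 13L/\beta, \quad u := M^{-4}, \quad k := 2\lceil M^{0.21}\rceil. \]
Then \eqref{standing} holds, and Proposition \ref{propframe}(iii) gives
\begin{equation}\label{stab}
\sigma\big((\langle\Theta\rangle + B(H))\setminus B(4H)\big) \leq \kappa|\Theta| \qquad (1 \leq H \leq P,\ |\Theta| \leq P^2).
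\end{equation}
Again choose a zero $y$ of $F_{1+u}$ and put $w := w_{y,1}$. We write $X \lesssim Y$ for $X \leq L^{O(1)}Y$, so that $\kappa \lesssim M^{-0.8}$. For $\nu \geq 0$ we write $\|g\|_{L^j(\nu)} := (\E\nu|g|^j)^{1/j}$.

We begin with a moment estimate, which follows the usual proof of Rudin's inequality.

\begin{lemma}\label{lemmom}
Let $\Gamma$ be a possibly empty $B(M)$-dissociated set with $|\Gamma| \leq M^2/2$. Let $R$ be a real Riesz product on $\Gamma$, and put $\Omega := \langle\Gamma\rangle + B(M)$. Suppose that $S = -S$ and that $\sigma(S\cap(\langle\Theta\rangle+\Omega)) \leq 2\kappa|\Theta|$ whenever $|\Theta| \leq M^2$. Then for even $j \geq 2$,
\[ \|f_S\|_{L^j(wR)} \ll \sqrt{j\kappa(\sigma(S)+\kappa)}. \]
\end{lemma}

\begin{proof}
Put $m := \lfloor\sigma(S)/\kappa\rfloor + 1 \leq M^2/2$. Let $\Theta$ be $\Omega$-dissociated with $|\Theta| \leq m$, and let $\ell := \sum_{\theta\in\Theta}\re(\zeta_\theta\chi_\theta)$ with $|\zeta_\theta| = 1$. The set $\Theta\cup\Gamma$ is $B(M)$-dissociated. Since $e^{\lambda v} \leq \cosh\lambda + v\sinh\lambda$ for $|v| \leq 1$, Lemma \ref{lemriesz}(i) shows that $\E wRe^{\lambda\ell} \leq 2e^{m\lambda^2/2}$ for all real $\lambda$. Hence $\|\ell\|_{L^j(wR)} \ll \sqrt{jm}$.

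Let $b(r) := |\E wRf_S^{j-1}\chi_r|$. Choosing the $\zeta_\theta$ suitably and using H\"older's inequality, we get $\sum_{\theta\in\Theta} b(\theta) \ll \sqrt{jm}\,\|f_S\|_{L^j(wR)}^{j-1}$. By Lemma \ref{lemcover},
\[ \|f_S\|_{L^j(wR)}^j \leq \sum_{r\in S}|\wh f(r)|b(r) \ll \kappa\sqrt{jm}\,\|f_S\|_{L^j(wR)}^{j-1}. \qedhere \]
\end{proof}

\begin{lemma}\label{lemsign}
If $\Gamma$ is $B(5kM)$-dissociated and $|\Gamma| \leq M^{1.55}$, then
\[ \sum_{\gamma\in\Gamma}|\E w\sgn(f)\chi_\gamma| \lesssim k. \]
\end{lemma}

\begin{proof}
We first choose the frequencies to delete. Put $\Omega := \langle\Gamma\rangle + B(M)$, and for a finite sequence $\Xi$ let $D(\Xi) := (\langle\Xi\rangle+\Omega)\setminus B(4M)$. Choose $\Xi$ to maximise $\sigma(D(\Xi)) - 2\kappa|\Xi|$, and write $D := D(\Xi)$. Comparison with the empty sequence gives $2\kappa|\Xi| \leq \sigma(D)$, and in particular $|\Xi| \leq M^2$. Also $\sigma(D) \leq \kappa(|\Xi|+|\Gamma|)$ by \eqref{stab}. Hence
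\[ \sigma(D) \leq 2\kappa|\Gamma| \lesssim M^{0.75}. \]
By \eqref{stab}, Lemma \ref{lemmom} applies to $D$ with the empty dissociated set. It gives $\|f_D\|_{L^{200}(w)} \lesssim M^{-0.025}$, and so
\begin{equation}\label{deleted}
\E w1_{|f_D| > 1/2} \lesssim M^{-5}.
\end{equation}

Let $h := f - f_D$. We claim that, for every real Riesz product $R$ on $\Gamma$,
\begin{equation}\label{hmom}
\|h\|_{L^k(wR)} \lesssim M^{0.205}.
\end{equation}
Write $h = g + f_S$, where $g := f_{B(4M)}$ and $S$ is the complement of $D\cup B(4M)$. Appending a sequence $\Theta$ to $\Xi$ enlarges $D$ by at least $S\cap(\langle\Theta\rangle+\Omega)$. By maximality this set has mass at most $2\kappa|\Theta|$. Lemma \ref{lemmom} therefore bounds the contribution of $f_S$ by $O(\sqrt{k\kappa M})$, which is acceptable.

The spectrum of $g^k$ lies in $B(4kM)$. So every nontrivial term in the expansion of $R$, when multiplied by $g^k$, has spectrum outside $B(kM)$. These products have total coefficient mass at most $2^{|\Gamma|}M^k$, and Lemma \ref{lemcut}(i) and (iii) give
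\[ \E wRg^k = \E wg^k + O(1) = \EE G_0(y+Z_1)^k + O(1). \]
Now $|G_1(y)| = |G_1(y) - F_{1+u}(y)| \leq Mu + Me^{-16M^2} \leq 1$. By \eqref{ito} and Lemma \ref{lemder}, $G_0(y+Z_1) - G_1(y)$ is the final value of a continuous martingale whose quadratic variation is always $O(ML/\beta)$. Its $L^k$-norm is thus $O(\sqrt{kML/\beta})$. This proves \eqref{hmom}.

Put $U := M^{0.207}$. There is a real polynomial $\Phi$ of degree $O(UL) \leq k$ with
\[ |\Phi| \leq 1 \ \text{ on } [-U,U], \qquad |\Phi(v) - \sgn v| \leq M^{-2} \ \text{ for } \tfrac12 \leq |v| \leq U. \]
The construction is standard (compare \cite{DGJSV}). Jackson's theorem supplies a polynomial of degree $O(U)$ with these properties but with error $1/2$. One composes it with $v \mapsto \int_0^v(1-t^2)^j\,dt\big/\int_0^1(1-t^2)^j\,dt$ for a suitable $j = O(L)$.

A polynomial of degree at most $k$ that is bounded by $1$ on $[-1,1]$ has coefficients of size $e^{O(k)}$, and is bounded by $|2v|^k$ for $|v| \geq 1$. Thus $\log(2+\|\wh{\Phi(h)}\|_1) \lesssim k$, and $|\Phi(h)| \leq (2h/U)^k$ wherever $|h| > U$. By \eqref{hmom} we have $\E wR(2h/U)^k \leq 2^{-k}$. Hence $\E wR|\Phi(h)| \leq 3$, and Lemma \ref{lemriesz}(ii) gives
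\[ \sum_{\gamma\in\Gamma}|\E w\Phi(h)\chi_\gamma| \lesssim k. \]

It remains to use the assumption $|f| \geq 1$. At points where $|f_D| \leq 1/2$ and $|h| \leq U$, it implies that $|\Phi(h) - \sgn f| \leq M^{-2}$. The other points are controlled by \eqref{deleted} and by the bound $\E w(2h/U)^k \leq 2^{-k}$. Altogether $\E w|\Phi(h) - \sgn f| \ll M^{-2}$. As $|\Gamma| \leq M^2$, the lemma follows.
\end{proof}

The next lemma says that $F_u$ is rarely close to zero.

\begin{lemma}\label{lemupper}
We have $\PP(|F_u(y+Z_1)| \leq 1/2) \lesssim M^{-0.34}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemcover} with $S$ the complement of $B(20kM)$, $\Omega = B(5kM)$, $m = \lfloor M^{1.55}\rfloor$ and $b(r) = |\E w\sgn(f)\chi_r|$. By \eqref{stab} and Lemma \ref{lemsign},
\[ \sum_{r\in S}|\wh f(r)|b(r) \lesssim (\kappa + M/m)k \lesssim M^{-0.34}. \]
On $B(20kM)$ we have $1 - e^{-u\|r\|^2} \ll M^{-1.58}$. It follows that
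\begin{equation}\label{local}
\E w|f| - \E w|f^{(u)}| \leq \E w\sgn(f)(f - f^{(u)}) \lesssim M^{-0.34}.
\end{equation}

We estimate the two terms on the left in terms of $F_u$. By Jackson's theorem, $|v|$ is within $O(1/M)$ of a polynomial of degree at most $M^2$ on $[-M,M]$. As a polynomial in $v/M$, this has coefficients of size $e^{O(M^2)}$. So Lemma \ref{lemcut}(iii) gives
\[ \E w|f^{(u)}| = \EE|F_u(y+Z_1)| + O(1/M). \]

Next put $A_s(z) := \E w_{z,s}|f|$. Since $|f| \geq 1$, Lemma \ref{lemcut}(ii) gives $A_u \geq \max(1,|F_u|) - O(1/M)$. Hence
\[ A_{1+u}(y) = \EE A_u(y+Z_1) \geq \EE\max(1,|F_u(y+Z_1)|) - O(1/M). \]
For $s \geq 1$, the function $A_s$ is the convolution of $A_{1/2} = O(M)$ with the heat kernel at time $s - 1/2$. The time derivative of that kernel has $L^1$-norm at most $2d$. So $A_{1+u}(y)$ differs from $A_1(y) = \E w|f|$ by $O(Mdu) = O(1/M)$.

Substituting into \eqref{local}, we get $\EE\max(1 - |F_u(y+Z_1)|,0) \lesssim M^{-0.34}$, which implies the result.
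\end{proof}

On the other hand, the bound on the Hessian forces $F_u$ to be small fairly often.

\begin{lemma}\label{lemlower}
We have $\PP(|F_u(y+Z_1)| \leq 1/2) \gtrsim M^{-0.3}$.
\end{lemma}

\begin{proof}
If $d = 0$ then $F_u = 0$, so assume that $d \geq 1$. Put $Y_s := y + Z_{1+u-s}$. As $s$ decreases from $1+u$ to $u$, the martingale $F_s(Y_s)$ runs from $0$ to $F_u(y+Z_1)$. Divide it into three stages at
\[ s_0 := 1+u, \quad s_1 := M^{-4/3}, \quad s_2 := M^{-8/3}, \quad s_3 := u. \]
By the Markov property, it suffices to show that, conditionally on any value of $Y_{s_j}$, the increment from $s_j$ to $s_{j+1}$ has modulus at most $1/6$ with probability $\gtrsim M^{-0.1}$.

Work under this conditioning. By \eqref{ito} and L\'evy's characterisation of Brownian motion, the increment is $\int a_s\,dW$. Here $a_s := \sqrt2|\nabla F_s(Y_s)|$, and $W$ is a standard real Brownian motion in the time variable $s_j - s$. The variable $\xi := \int(\EE a_s)\,dW$ is a centred Gaussian. By Lemma \ref{lemder} its variance is $O(ML/\beta) \lesssim M^{0.2}$, so
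\[ \PP(|\xi| \leq 1/12) \gtrsim M^{-0.1}. \]

The same lemma shows that $|\nabla F_s|$ is $O(1/\beta s)$-Lipschitz. The Gaussian Poincar\'e inequality then gives $\operatorname{Var}a_s \ll s_j/(\beta s)^2$, and therefore
\[ \EE\Big|\int a_s\,dW - \xi\Big|^2 = \int_{s_{j+1}}^{s_j}\operatorname{Var}a_s\,ds \ll \frac{s_j}{\beta^2s_{j+1}} \lesssim M^{-4/15}. \]
So the increment differs from $\xi$ by more than $1/12$ with probability $\lesssim M^{-4/15}$. This is negligible compared with $M^{-0.1}$.
\end{proof}

Lemmas \ref{lemupper} and \ref{lemlower} contradict each other for large $M$. This proves Theorem \ref{thmB}. \qed

\end{document}
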